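\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\V}{\mathbb V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\Perv}{\mathrm{Perv}_0}
\newcommand{\EMHS}{\mathrm{EMHS}}
\newcommand{\irr}{\mathrm{irr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
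\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\HL}{HL}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Hodge loci of exponential Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cattani, Deligne and Kaplan proved that the Hodge loci of a variation of Hodge structure are algebraic. We extend their theorem to exponential mixed Hodge structures. We then show that, outside one explicit hypersurface, the Hodge classes in all tensor powers come from classical variations. It follows that the whole Hodge locus of a Lie-irreducible family, isolated points included, is not Zariski dense. We also characterize Hodge classes by the irregular Hodge filtration, and give an application to values of $E$-functions of several variables.
\end{abstract}

\tableofcontents

\section{Introduction}

In a family of smooth projective varieties, the locus where a flat rational cohomology class is a Hodge class is defined by transcendental equations. It is nevertheless algebraic, by a theorem of Cattani, Deligne and Kaplan \cite{CDK}. Taking all classes in all tensor powers gives a countable union of subvarieties, and it is a central problem to decide when this union is Zariski dense. Baldi, Klingler and Ullmo \cite{BKU} obtained strong results for the components of positive period dimension. Much less is known about isolated points; see \cite{BBU} for recent progress.

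Both questions make sense for a variety $X$ with a regular function $f$. The rapid decay cohomology $H^n(X,f)$ carries an exponential mixed Hodge structure in the sense of Kontsevich and Soibelman \cite{KoS}, and its de Rham realization carries the irregular Hodge filtration \cite{Del,ESY}. The basic example is the Bessel family
\begin{equation}\label{eq:bessel}
B(s)=H^1(\Gm,\,x+s/x),\qquad s\in\C^\times .
\end{equation}
One of its periods is $2\pi i\sum_k s^k/k!^2$, which has infinitely many zeros. So the period map does not have the tame behaviour at infinity on which the classical proofs rest. In fact the literal analogue of the theorem of \cite{CDK} is false: the locus where a rational class lies in the middle step of the irregular Hodge filtration can be a transcendental curve (Section~\ref{sec:bessel}).

In this article we prove algebraicity for Hodge classes in the categorical sense. We also reduce the density problem to the classical one, and settle it for Lie-irreducible families.

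An exponential mixed Hodge structure $K$ is a mixed Hodge module on $\A^1$ without cohomology. For $c\in\C$, its largest submodule supported at $c$ is a mixed Hodge structure $V_c(K)$, and $\bigoplus_cV_c(K)$ embeds in the Betti fibre of $K$. A \emph{Hodge class} of $K$ is a morphism from the unit object to $K$, or equivalently a Hodge class of type $(0,0)$ in $V_0(K)$. A \emph{twisted Hodge class} is a Hodge class of type $(0,0)$ in $\bigoplus_cV_c(K)$.

A \emph{variation} $N$ over a smooth connected variety $S$ (Definition~\ref{def:var}) has fibres $N_s$, a Betti local system $H=H(N)$, and \emph{critical values} $u_1,\dots,u_k$. After a finite \'etale cover the $u_i$ are regular functions on $S$, and we always assume this. Every algebraic family $H^n(X_s,f_s)$ is a variation over a dense open subset of its base. The local system $W_0H$ has a flat bilinear form $Q$ coming from a polarization (Section~\ref{sec:var}).

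\begin{theorem}\label{thm:alg}
Let $N$ be a variation on $S$ whose local system $H$ contains a flat lattice $H_\Z$, and let $C\geq0$. The pairs $(s,\gamma)$, where $\gamma\in H_{\Z,s}$ is a Hodge class with $Q(\gamma,\gamma)\leq C$, form a closed analytic subset of the total space of $H_\Z$. This subset has finitely many irreducible components, and the normalization of each is an algebraic variety, finite over $S$. In particular its image in $S$ is Zariski closed. The same holds for twisted Hodge classes.
\end{theorem}

Our main result treats all tensor powers at once. Let $\Lambda\subset\mathcal O(S)$ be the additive group generated by the critical values. The \emph{resonance locus} $\Res(N)\subsetneq S$ is the union of the zero sets of those functions
\begin{equation}\label{eq:four}
u_i-u_j-u_p+u_q\qquad(1\leq i,j,p,q\leq k)
\end{equation}
that do not vanish identically. A \emph{tensor construction} is a finite direct sum of Tate twists of products of copies of $N$ and its dual.

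\begin{theorem}\label{thm:main}
Let $N$ be a variation on $S$. For each tensor construction $N'$ there are classical admissible variations of mixed Hodge structure $\V_a(N')$ on $S$, indexed by $a\in\Lambda$ and almost all zero, whose direct sum is a local subsystem of $H(N')$, such that
\[
V_c(N'_s)=\bigoplus_{a(s)=c}\V_a(N')_s
\]
as mixed Hodge structures, for all $c\in\C$ and all $s\in S\setminus\Res(N)$.
\end{theorem}

The point is that the excluded set does not depend on $N'$. The critical values of the various $N'$ collide along infinitely many hypersurfaces, whose union is usually dense. By Noetherian induction, $S$ has a \emph{finite} stratification such that on each stratum all Hodge tensors are described by classical variations. Classical variations are themselves examples, with the single critical value $0$, and we prove nothing new about them.

\paragraph{Non-density.}
The \emph{Hodge locus} $\HL(S,N)$ is the set of points where some tensor construction has a Hodge class that does not remain Hodge on a neighbourhood. Let $G_s$ be the Mumford--Tate group of $N_s$, and let $P_s\subset G_s$ be the Tannakian group of the underlying perverse sheaf. In the geometric case, $P_{s,\C}$ is the differential Galois group of the connection $t\mapsto H^n_{\mathrm{dR}}(X_s,tf_s)$. We call $N$ \emph{Lie-irreducible} if $P_s^\circ$ acts absolutely irreducibly on $H_s$ for very general $s$. Let $\sigma$ be the sum of the critical values, counted with multiplicity.

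\begin{corollary}\label{cor:dense}
\begin{enumerate}
\item If $N$ is Lie-irreducible, then $\HL(S,N)$ is not Zariski dense. It is contained in $\Res(N)$ if $\sigma=0$, and in $\Res(N)\cup\sigma^{-1}(0)$ otherwise.
\item Let $N$ be arbitrary. If $G_s^\circ$ is a torus at one point outside $\Res(N)$, then at every point outside $\Res(N)$ the perverse sheaf underlying $N_s$ is a direct sum of objects with a single singular point.
\end{enumerate}
\end{corollary}

\paragraph{The irregular Hodge filtration.}
Replacing $f$ by $tf$ turns a Betti class $\gamma$ into a flat section $\gamma(t)$ of a connection on $\Gm$. The next result identifies the condition on the filtration that does cut out algebraic loci.

\begin{theorem}\label{thm:irr}
Let $K$ be a pure exponential Hodge structure of weight $0$. A rational class $\gamma$ is a twisted Hodge class if and only if $\gamma(t)\in F^0_\irr$ for all $t$ near $1$.
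\end{theorem}

\paragraph{Values of $E$-functions.}
The Siegel--Shidlovskii theorem computes transcendence degrees along one line at a time. The proof of Theorem~\ref{thm:main} controls how the answer depends on the line. This gives a statement in several variables, Corollary~\ref{cor:E}.

\paragraph{Idea of the proofs, and earlier work.}
For Theorem~\ref{thm:alg} we work with the regular Hodge module $N$ instead of its Fourier transform. We apply the mixed version of \cite{CDK}, due to Brosnan, Pearlstein and Schnell \cite{BPS}, on each stratum where the critical values stay apart. We then extend the classes across the collisions. Terenzi \cite{Ter} has studied the corresponding loci for Nori motives. We know of no earlier treatment of the exponential case.

For Theorem~\ref{thm:main} we use that $P_s$ is generated by a torus $T_s$ and one monodromy operator. This is a topological form of Ramis's density theorem \cite[Ch.~8]{vdPS}; compare \cite[Ch.~2]{FJ}. Only the torus varies with $s$. Outside $\Res(N)$, it has the same weight spaces in $\End(H_s)$ as the generic torus, which therefore normalizes $P_s^\circ$. This step is Gabber's torus trick \cite[Ch.~1]{Katz}, which Katz used to determine Galois groups when the critical values satisfy few relations of the form \eqref{eq:four}. We combine it with a triangular factorization of the monodromy to show that $P_s$ is normal in the generic group, with a torus as quotient. No semisimplicity is needed. For general families of differential equations, specialization theorems such as Hrushovski's \cite{Hru} exclude a countable union of subvarieties.

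For Theorem~\ref{thm:irr} we pass to the limit at $t=0$ and use the monodromy weight filtration of a pure Hodge module. This technique is used in \cite{FSY,QSS} to compute irregular Hodge numbers.

\paragraph{Plan of the paper.}
Section~\ref{sec:prelim} introduces variations and their tensor constructions. Section~\ref{sec:alg} proves Theorems~\ref{thm:alg} and~\ref{thm:irr}. Section~\ref{sec:groups} determines the groups $P_s$ and proves Theorem~\ref{thm:main}. Applications are in Section~\ref{sec:app} and examples in Section~\ref{sec:ex}.

\paragraph{Notation.}
Varieties are quasi-projective over $\C$. Sheaves, mixed Hodge modules \cite{Saito} and algebraic groups have coefficients in $\Q$. We write $i_c$ for the inclusion of a point $c\in\A^1$, and $i_a\colon S\to S\times\A^1$ for the graph of a function $a$. We identify smooth mixed Hodge modules with admissible variations of mixed Hodge structure. Shifts and weights in families are normalized to agree with those of the fibres. A point of $S$ is \emph{very general} if no nonzero element of $\Lambda$ vanishes there. Such points are dense, since $\Lambda$ is countable.

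\section{Variations of exponential Hodge structure}\label{sec:prelim}

We recall the two Tannakian categories that we need in Section~\ref{sec:emhs}, and pass to families in Section~\ref{sec:var}.

\subsection{Recollections on exponential Hodge structures}\label{sec:emhs}

References for this subsection are \cite[\S4]{KoS}, \cite{FJ} and \cite[Ch.~12]{Katz}. Let $\Perv$ be the category of perverse sheaves $K$ on $\A^1$ with $R\Gamma(\A^1,K)=0$. Each object is of the form $\cF[1]$, for a constructible sheaf $\cF$. Let $\EMHS$ be the category of mixed Hodge modules whose perverse sheaf lies in $\Perv$. Both categories are Tannakian for additive convolution $*$.

Let $j\colon\Gm\hookrightarrow\A^1$ be the inclusion. The functor $\Pi(K)=K*j_!\Q[1]$ is exact, kills constant objects, and is left adjoint to the inclusion of $\Perv$ in perverse sheaves. The same holds for Hodge modules. Put $E(c)=\Pi(i_{c*}\Q)$, so that $E(0)$ is the unit object. An object of $\EMHS$ is \emph{pure of weight $w$} if it equals $\Pi(A)$ for a pure Hodge module $A$ of weight $w$.

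For an angle $\theta$ and $R\gg0$, put
\[
\omega_\theta(K)=H^0\bigl(\A^1,\{\operatorname{Re}(e^{-i\theta}x)\geq R\};K\bigr).
\]
This functor is exact on all perverse sheaves and satisfies $\omega_\theta\circ\Pi=\omega_\theta$. The cup product makes it a fibre functor on $\Perv$. The Betti fibre is $\omega=\omega_0$. Letting $\theta$ make a full turn defines a tensor automorphism $m$. We write $P(K)\subset G(K)\subset\GL(\omega(K))$ for the Tannakian groups of $K$ in $\Perv$ and in $\EMHS$.

Put $V_c(K)=H^0i_c^!K$. The inclusion $\bigoplus_ci_{c*}V_c(K)\subset K$ gives $\bigoplus_cV_c(K)\subset\omega(K)$. By adjunction,
\begin{equation}\label{eq:Vc}
V_c(K)=\Hom_{\Perv}(E(c),K).
\end{equation}
In particular $V_0(K)$ is the space of $P(K)$-invariants.

The Fourier transform of the $\mathcal D$-module of $K$ restricts to a connection $\cH(K)$ on $\Gm$, with coordinate $t$, which is regular at $0$. Its flat sections near $t=1$ form the space $\omega(K)\otimes\C$, and its differential Galois group is $P(K)_\C$.

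\subsection{Families}\label{sec:var}

Let $S$ be smooth and connected, and let $\pi\colon S\times\A^1\to S$ be the projection.

\begin{definition}\label{def:var}
A \emph{variation} on $S$ is a mixed Hodge module $N$ on $S\times\A^1$ with $\pi_*N=0$ and with the following property. After a finite \'etale cover of $S$, its characteristic variety is contained in the union of the zero section and the conormal bundles to the graphs of finitely many regular functions. The distinct functions that occur are the \emph{critical values}, and their multiplicities are those in the characteristic cycle.
\end{definition}

The graphs are allowed to meet. Any mixed Hodge module with $\pi_*N=0$ is a variation over a dense open subset of $S$, because its singular locus is finite \'etale over such a subset. For $(p,f)\colon X\to S\times\A^1$, apply the relative version of $\Pi$ to the cohomology modules of $(p,f)_*\Q_X$. Over a dense open subset this gives the variations with fibres $H^n(X_s,f_s)$, and integral cohomology provides lattices.

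Every base change $S'\times\A^1\to S\times\A^1$ with $S'$ smooth is non-characteristic for $N$ and its subquotients. So it is exact on these modules, and respects weights and polarizations \cite[\S2.25]{Saito}. Since $N$ is smooth near $S\times\{\infty\}$, the pull-back $N_{S'}$ is again a variation. The spaces $\omega(N_s)$ form a local system $H(N)$, by the estimate for the microsupport of a proper direct image \cite[\S5.4]{KS}. The same holds for subquotients of $N$.

Choose a polarization of $A=\gr^W_0N$. Verdier duality pairs $\omega_0(A_s)$ with $\omega_\pi(A_s)$, and a half turn identifies these two spaces. This gives a flat bilinear form on $\gr_0^WH$, whose pull-back to $W_0H$ we call $Q$. The punctual part of $A_s$ is an orthogonal summand, on which the half turn is the identity. So $Q$ restricts to a polarization of $\gr_0^W\bigoplus_cV_c(N_s)$.

\begin{lemma}\label{lem:tensor}
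The convolution and the dual of variations, taken relative to $S$, are variations. Their formation commutes with base change and with $H(\cdot)$. The critical values of a tensor construction on $N$ lie in $\Lambda$.
\end{lemma}

\begin{proof}
Let $N_1$ and $N_2$ be variations. We use the estimates of \cite[\S5.4]{KS}. The characteristic variety of $N_1\boxtimes_SN_2$ on $S\times\A^2$ consists of covectors
\[
\xi\,(dx-da)+\eta\,(dy-db),
\]
where $a$ and $b$ are critical values, $\xi=0$ unless $x=a$, and $\eta=0$ unless $y=b$.

Compactify the fibres of the map $(s,x,y)\mapsto(s,z)$, $z=x+y$, by adding $x=\infty$. The module is smooth on a punctured neighbourhood of this divisor. So the direct image commutes with base change, and the divisor contributes only the zero section to its characteristic variety. A covector as above comes from $S\times\A^1_z$ only if $\xi=\eta$. It is then either zero or conormal to the graph of $a+b$. Thus the direct image is non-characteristic along the fibres of $\pi$, and restricts to $N_{1,s}*N_{2,s}$ on them. Hence it is a variation.

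Up to a Tate twist, the dual is obtained by applying $\Pi$ to the pull-back of the Verdier dual by $x\mapsto-x$. It is therefore a variation with critical values $-u_i$. The cup product and the Verdier pairing are defined over $S$, which gives the assertion on $H(\cdot)$.
\end{proof}

\begin{lemma}\label{lem:Va}
Let $N$ be a variation and $a\in\mathcal O(S)$. There is an admissible variation of mixed Hodge structure $\V_a(N)$ on $S$, zero unless $a$ is a critical value, with a morphism $i_{a*}\V_a(N)\to N$. These morphisms embed $\bigoplus_a\V_a(N)$ in $H(N)$. For all $s$ and $c$ they give an injection of mixed Hodge structures
\begin{equation}\label{eq:sp}
\bigoplus_{a(s)=c}\V_a(N)_s\longrightarrow V_c(N_s),
\end{equation}
which is bijective if the numbers $u_i(s)$ are distinct.
\end{lemma}

\begin{proof}
Let $S'\subset S$ be the dense open subset where the $u_i(s)$ are distinct. Locally over $S'$, the perverse sheaf of $N$ is topologically a product. So $\V_a=\cH^0i_a^!N_{S'}$ is smooth when $a$ is a critical value, and \eqref{eq:sp} is bijective over $S'$. For the other $a$ we put $\V_a=0$.

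The sum of the $\V_a$ is a local subsystem of $H(N)|_{S'}$. Each summand extends to a local subsystem on $S$, because $\pi_1(S')\to\pi_1(S)$ is surjective. Hence the intermediate extension $\V_a(N)$ of the Hodge module $\V_a$ is smooth. The condition on the characteristic variety shows that $N$ has no nonzero subquotient supported over $S\setminus S'$. So $N$ is the intermediate extension of $N_{S'}$, and the morphism $i_{a*}\V_a\to N_{S'}$ extends to $S$. Restricting it to a fibre gives \eqref{eq:sp}, which is injective because both sides embed in $H(N)_s$.
\end{proof}

\section{Algebraicity of Hodge loci}\label{sec:alg}

We prove Theorem~\ref{thm:alg} in Section~\ref{sec:cdk}, and compare Hodge classes with the irregular Hodge filtration in Section~\ref{sec:irr}.

\subsection{Proof of Theorem~\ref{thm:alg}}\label{sec:cdk}

We use the following result.

\begin{theorem}[\cite{CDK,BPS}]\label{thm:bps}
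Let $\V$ be an admissible graded-polarized variation of integral mixed Hodge structure on a smooth variety $Z$. The integral Hodge classes of type $(0,0)$ whose image in $\gr^W_0\V$ has bounded self-pairing form an algebraic variety, finite over $Z$.
\end{theorem}

Partition $S$ into finitely many smooth connected locally closed subvarieties $Z$, on which each $u_i$ and each $u_i-u_j$ vanishes either identically or nowhere. By Lemma~\ref{lem:Va}, the Hodge classes over $Z$ are those of $\V_0(N_Z)$, and the twisted Hodge classes are those of $\bigoplus_a\V_a(N_Z)$. These variations inherit lattices from $H_\Z$, and $Q$ polarizes their weight zero parts. By Theorem~\ref{thm:bps}, the part of our locus over $Z$ is algebraic and finite over $Z$.

Let $Y$ be the normalization of one of its irreducible components. Let $\overline Y$ be the normalization, in the function field of $Y$, of the closure of the image of $Y$ in $S$. Then $\overline Y$ is finite over $S$ and contains $Y$ as a dense open subset. Write the tautological section of $H$ over $Y$ as $\gamma=\sum_a\gamma_a$, with $\gamma_a$ in $\V_a(N_Z)$. Since $\overline Y$ is normal, each $\gamma_a$ extends to a flat section over $\overline Y$. The sum $\gamma$ stays integral, and $Q(\gamma,\gamma)$ is constant.

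Let $y\in\overline Y$. Choose a smooth connected curve $D\to\overline Y$ that passes through $y$ and meets $Y$. Each $a$ is the restriction of a function on $S$, so it defines a function on $D$. Over a dense open subset of $D$, the section $\gamma_a$ is a Hodge class of $\V_a(N_D)$. This is a variation of mixed Hodge structure on all of $D$, so $\gamma_a$ is a Hodge class everywhere by continuity. By \eqref{eq:sp}, $\gamma_a(y)$ is a Hodge class of $V_{a(y)}(N_y)$.

Thus our locus is the union of the images of the finitely many maps $\overline Y\to H_\Z$. These maps are holomorphic, finite and generically injective. The theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:irr}}\label{sec:irr}

For $K\in\EMHS$, let $\psi_\infty K$ be the limit mixed Hodge structure at $x=\infty$ of the variation of mixed Hodge structure that $K$ defines generically. Let $\psi_0\cH(K)$ be the space of nearby cycles at $t=0$. In both cases all eigenvalues of monodromy are included. We need two known properties.
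\begin{enumerate}
\item[(F1)] $F^0_\irr\cH(K)$ is an algebraic subbundle, and morphisms in $\EMHS$ are strict for it. If $K=\Pi(i_{c*}V)$, it is the subbundle spanned by $F^0V$. See \cite{ESY,SY}.
\item[(F2)] The stationary phase isomorphism $\psi_0\cH(K)\simeq\psi_\infty K\otimes\C$ is functorial in the underlying perverse sheaf. It takes the subspace induced by $F^0_\irr$ to $F^0\psi_\infty K$. See \cite{Sab97} for the comparison with the Brieskorn lattice, and \cite{Sab10,SY} for the relation of that lattice to $F_\irr$.
\end{enumerate}

By (F1), a class $\gamma\in\bigoplus_cV_c(K)$ lies in $F^0_\irr$, for one $t$ or for all $t$, exactly when it is a twisted Hodge class. So it suffices to show that a rational class $\gamma$ with $\gamma(t)\in F^0_\irr$ for all $t$ near $1$ belongs to $\bigoplus_cV_c(K)$.

The flat sections that lie in a given algebraic subbundle form a subspace stable under the differential Galois group. Let $L\subset K$ be the subobject in $\Perv$ that corresponds to the representation of $P(K)$ generated by $\gamma$. Then $\cH(L)\subset F^0_\irr\cH(K)$. By (F2), the rational subspace $\psi_\infty L$ is contained in $F^0\psi_\infty K$.

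Write $K=\Pi(A)$, where $A$ is pure of weight $0$ and has no constant summand. Then $A\subset K$. The perverse sheaf of $A$ is semisimple, so $L=\Pi(B)$ for a perverse subsheaf $B\subset A$. By strictness, $\psi_\infty B\subset F^0\psi_\infty A$.

Generically, $A$ is a polarized variation of Hodge structure of weight $-1$. So the weight filtration of $\psi_\infty A$ is the monodromy filtration centred at $-1$, and the kernel of the nilpotent part of the monodromy lies in $W_{-1}$. If $\psi_\infty B$ were nonzero, it would meet this kernel. We would get a nonzero rational vector in $F^0\cap W_{-1}$, which is impossible. Hence $B$ has finite support, and $\gamma\in\omega(B)\subset\bigoplus_cV_c(K)$. \qed

\section{Tannakian groups in families}\label{sec:groups}

In Section~\ref{sec:gen} we give generators for the group of a single perverse sheaf. In Section~\ref{sec:spec} we determine how this group varies, and in Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main}.

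\subsection{Generators}\label{sec:gen}

Let $K=\cF[1]\in\Perv$ have singular points $c_1,\dots,c_k$, and let $\Lambda_K\subset\C$ be the group they generate. Call $\theta$ \emph{admissible} if the numbers $\operatorname{Im}(e^{-i\theta}c_j)$ are distinct. The rays $\ell_{c_j}=c_j-e^{i\theta}\R_{\geq0}$ are then disjoint, and their complement $\Omega$ is contractible.

Put $V=\omega_\theta(K)=H^0(\Omega,\cF)$. Each stalk $\cF_{c_j}$ embeds in $V$, and $H^1_{\ell_{c_j}}(\A^1,\cF)=V/\cF_{c_j}$. So $R\Gamma(\A^1,\cF)$ is computed by the complex
\begin{equation}\label{eq:cx}
V\longrightarrow\bigoplus_jV/\cF_{c_j},
\end{equation}
and this map is bijective. We obtain a grading $V=\bigoplus_jV^{c_j}$ with $\cF_{c_j}=\bigoplus_{i\neq j}V^{c_i}$. Here $V^c$ is the image of the cohomology with supports in $\ell_c$. The grading is locally constant in $\theta$. Let $T(K)\subset\GL(V)$ be the split torus with character group $\Lambda_K$ that acts on $V^c$ through $c$.

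\begin{proposition}\label{prop:gen}
The group $P(K)$ is the Zariski closure of the group generated by $T(K)$ and $m$. Moreover $m=n_-\,d\,n_+$, where $n_\pm$ are unipotent elements of $P(K)$ and $d$ preserves the grading of $V$.
\end{proposition}

\begin{proof}
After a small change of $\theta$, the map $c\mapsto\operatorname{Im}(e^{-i\theta}c)$ is injective on $\Lambda_K$, and so orders this group totally. Then $\theta$ is admissible for every object of the Tannakian category $\langle K\rangle$ generated by $K$. The gradings are functorial. They are compatible with the cup product, since $\ell_c+\ell_{c'}=\ell_{c+c'}$. Hence $T(K)\subset P(K)$.

Take any object of $\langle K\rangle$, and use the notation above for it. Let $m_j$ be the monodromy around $c_j$. It is the identity on $\cF_{c_j}$, that is, on $V^{c_i}$ for all $i\neq j$. If the $c_j$ are numbered monotonically, in the appropriate direction, then $m=m_1\cdots m_k$.

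Let $W\subset V$ be a graded subspace stable under $m_j\cdots m_k$. On $V^{c_j}$ this product agrees with $m_j$. So $W$ is stable under $m_j$, and hence under $m_{j+1}\cdots m_k$. By induction, a graded subspace $W$ stable under $m$ is stable under every $m_j$. It defines a subsheaf of $\cF$ with stalks $W\cap\cF_{c_j}$, for which \eqref{eq:cx} is again bijective. So $W$ comes from a subobject in $\Perv$. Thus $P(K)$ and the closed subgroup generated by $T(K)$ and $m$ have the same stable subspaces in every representation of $P(K)$. By Chevalley's theorem they are equal.

On $\bigoplus_{i\leq j}V^{c_i}$, the operator $m$ agrees with $m_1\cdots m_j$. The latter is invertible and is the identity on $\bigoplus_{i>j}V^{c_i}$. So all leading principal blocks of $m$ are invertible. Hence $m$ has a unique factorization $n_-dn_+$ with $d$ block diagonal and $n_-$, $n_+$ block unitriangular, lower and upper respectively. By uniqueness, the factors are compatible with subobjects, direct sums and tensor products. Considering graphs shows that they commute with morphisms. So they belong to $P(K)$.
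\end{proof}

\subsection{Specialization}\label{sec:spec}

Let $N$ be a variation, and put $S^\circ=S\setminus\Res(N)$ and $P_s=P(N_s)$. Taking $p=q$ in \eqref{eq:four} shows that the $u_i(s)$ are distinct on $S^\circ$.

Each point of $S^\circ$ has a contractible neighbourhood $U$ on which a single angle is admissible. The perverse sheaf of $N$, together with the rays, is topologically trivial over $U$. So if we trivialize $H$ on $U$, the operator $m$ and the grading $H=\bigoplus_iH^{u_i}$ are constant. Let $T\subset\GL(H)$ be the split torus with character group $\Lambda$ that acts on $H^{u_i}$ through $u_i$. Evaluation at $s$ is a surjection $\Lambda\to\Lambda_{N_s}$, which identifies $T_s=T(N_s)$ with a subtorus of $T$.

Let $P$ be the Zariski closure of the group generated by $T$ and $m$. By Proposition~\ref{prop:gen}, $P_s\subset P$ for all $s\in U$, with equality at very general points. In particular $P$ does not depend on the choices, and it defines a flat family of groups on $S^\circ$.

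A character of $P$ that is trivial on $m$ is determined by its restriction $a\in\Lambda$ to $T$. We denote it by $\chi_a$, and write $\Lambda_0\subset\Lambda$ for the subgroup of those $a$ that occur. At a very general point $\eta$, the character $\chi_a$ corresponds to the object $E(a(\eta))$. So $\Lambda_0$ does not depend on $U$.

\begin{theorem}\label{thm:group}
For every $s\in S^\circ$, the subgroup $P_s$ is normal in $P$, and $P=T\cdot P_s$. Moreover
\[
P_s=\bigcap_{a\in\Lambda_0,\ a(s)=0}\ker\chi_a .
\]
\end{theorem}

\begin{proof}
The weights of $T$ on $\End(H)$ are the differences $u_i-u_j$. Since $s\notin\Res(N)$, distinct weights have distinct restrictions to $T_s$. So every subspace of $\End(H)$ that is stable under $T_s$ is stable under $T$. This applies to the Lie algebra of $P_s$. Hence $T$ normalizes $P_s^\circ$.

Write $m=n_-dn_+$ as in Proposition~\ref{prop:gen}, applied to $N_s$. The elements $n_\pm$ are unipotent, so they lie in $P_s^\circ$. Thus $P_s$ is generated by $P_s^\circ$ and $d$. The element $d$ preserves the grading, so it commutes with $T$. Therefore $T$ normalizes $P_s$, and $T\cdot P_s$ is a closed subgroup containing $T$ and $m$. It follows that $P=T\cdot P_s$ and that $P_s$ is normal.

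The group $P/P_s$ is a quotient of $T$, hence a split torus. So $P_s$ is the intersection of the kernels of the characters of $P$ that are trivial on $P_s$. These are the characters trivial on $m$ and on $T_s$, namely the $\chi_a$ with $a(s)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Lemma~\ref{lem:tensor}, $N'$ is a variation with critical values in $\Lambda$. Lemma~\ref{lem:Va} provides the variations $\V_a(N')$ and the injection \eqref{eq:sp}. It remains to prove that this injection is surjective at $s\in S^\circ$.

Work on a neighbourhood $U$ of $s$ as above, and regard $H'=H(N')$ as a representation of $P$. The object $E(c)$ is the rank one object with singular point $c$ and trivial monodromy. So by \eqref{eq:Vc} and Proposition~\ref{prop:gen}, for each $s'\in U$ we have
\begin{equation}\label{eq:eigen}
V_c(N'_{s'})=\{v\in H' : mv=v\text{, and $T_{s'}$ acts on $v$ through $c$}\}.
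\end{equation}
At a very general point the critical values of $N'$ are distinct. By Lemma~\ref{lem:Va} and flatness, $\V_a(N')$ is therefore the space of vectors that are fixed by $m$ and have weight $a$ for $T$.

By \eqref{eq:eigen}, $V_c(N'_s)$ is zero or is the eigenspace of a character of $P_s$. By Theorem~\ref{thm:group}, $T$ permutes the finitely many eigenspaces of $P_s$ in $H'$. Since $T$ is connected, it preserves each of them. So $V_c(N'_s)$ is spanned by weight vectors of $T$. Such a vector is fixed by $m$, and its weight $a$ satisfies $a(s)=c$. Hence it lies in $\V_a(N')_s$. \qed

\section{Applications}\label{sec:app}

We first treat the distribution of Hodge loci, and then values of $E$-functions.

\subsection{Proof of Corollary~\ref{cor:dense}}

(1) The group $P^\circ$ is reductive with scalar centre, so its derived group acts absolutely irreducibly. By Theorem~\ref{thm:group}, this derived group is contained in $P_s$ for every $s\in S^\circ$. Thus $P_s^\circ$ also acts absolutely irreducibly, and $P_s$ is reductive.

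A reductive group is the pointwise stabilizer of its invariant tensors. For $P_s$ these form the spaces $V_0(N'_s)$, which are stable under $G_s$. So $G_s$ normalizes $P_s$. By Schur's lemma, $G_s^\circ\subset\Gm\cdot P_s^\circ$, where $\Gm$ denotes the scalars.

Let $N'$ be a product of copies of $N$ and its dual. Then $G_s^\circ$ acts on $V_0(N'_s)$ by scalars. Its image is the Mumford--Tate group of this mixed Hodge structure, which is therefore pure of a single type $(p,p)$. So $\V_0(N')$ is a variation of type $(p,p)$. In it and in its Tate twists, a class that is Hodge at one point is Hodge everywhere.

Every character of $P$ has a positive power that is a power of the determinant, and the determinant restricts to $\sigma$ on $T$. So $\Lambda_0\subset\Q\sigma$. Suppose that $s\in S^\circ$, and that $\sigma=0$ or $\sigma(s)\neq0$. Then no nonzero element of $\Lambda_0$ vanishes at $s$. Since $\V_a(N')=0$ for $a\notin\Lambda_0$, Theorem~\ref{thm:main} gives $V_0(N'_s)=\V_0(N')_s$. Hence $s\notin\HL(S,N)$.

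(2) If $G_s^\circ$ is a torus, then $P_s$ has no nontrivial unipotent element. By Proposition~\ref{prop:gen}, $m=d$ commutes with $T$, so $P$ is commutative. Then $P_{s'}$ is commutative for all $s'\in S^\circ$. The weight spaces of $T_{s'}$ are therefore subobjects of $N_{s'}$, each with a single singular point. \qed

\subsection{Values of \texorpdfstring{$E$}{E}-functions of several variables}

For a Laurent polynomial $f$ in $n$ variables and $\beta\in\Z^n$, let $F_\beta(f)$ be the coefficient of $x^\beta$ in $e^{-f}$. Let $X$ be an irreducible cone, defined over $\Qb$, in the space of Laurent polynomials with a given finite support. Let $\delta$ be the transcendence degree over $\Qb(X)$ of the field generated by the functions $F_\beta|_X$.

The spaces $H^n(\Gm^n,f)$ form a variation $N$ on a finite \'etale cover $S$ of a dense open subset of $X$. For $s\in S$, let $f_s$ be the corresponding Laurent polynomial, and let $\rho(s)$ be the rank of $\{a\in\Lambda_0:a(s)=0\}$.

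\begin{corollary}\label{cor:E}
Let $s\notin\Res(N)$, and assume that $f_s$ has algebraic coefficients. Then
\[
\delta-\rho(s)\ \leq\ \operatorname{trdeg}_\Q\Q\bigl(F_\beta(f_s):\beta\in\Z^n\bigr)\ \leq\ \delta .
\]
In particular, if $P^\circ$ has no nontrivial character, the transcendence degree is $\delta$ at every algebraic point of a dense Zariski open subset of $X$.
\end{corollary}

\begin{proof}
The compact torus defines a flat section $\gamma$ of $H^\vee$. The forms $x^{-\beta}\,dx_1\cdots dx_n/(x_1\cdots x_n)$ generate $\cH(N_s)$, and their periods over $\gamma$ are $(2\pi i)^nF_\beta(tf_s)$. By differential Galois theory, the functions $F_\beta(tf_s)$ generate a field of transcendence degree $\dim(P_s\gamma)$ over $\C(t)$.

Their Taylor coefficients in $t$ are polynomials in the coefficients of $f_s$. Taking $s$ very general and generic over $\Qb$, and using that $X$ is a cone, we get $\delta=\dim(P\gamma)$.

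If $f_s$ has algebraic coefficients, the $F_\beta(tf_s)$ are $E$-functions. The differential system $\cH(N_s)$ is then defined over $\Qb$ and has no singularity at $t=1$. By the Siegel--Shidlovskii theorem \cite{Shi}, the transcendence degree of the values at $t=1$ equals that of the functions, which is $\dim(P_s\gamma)$. By Theorem~\ref{thm:group}, $P_s$ has codimension $\rho(s)$ in $P$. This gives both bounds.
\end{proof}

\section{Examples}\label{sec:ex}

The following examples show that the restrictions in our statements are needed.

\subsection{A transcendental locus}\label{sec:bessel}

The structure $B(s)$ in \eqref{eq:bessel} is pure of weight $1$, and $F^1_\irr$ is spanned by the class of $dx/x$ \cite{FSY}. Near $s=1$, let $e_1,e_2$ be the basis dual to the unit circle and the positive real axis. Then $F^1_\irr$ is spanned by $e_1+\tau(s)e_2$, where
\[
\tau(s)=\pm\,\frac{\int_0^\infty e^{-x-s/x}\,dx/x}{2\pi i\sum_{k\geq0}s^k/k!^2}.
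\]
We choose the orientations so that $\operatorname{Im}\tau(1)>0$. Let $E_\lambda$ be the Legendre family of elliptic curves, with $F^1H^1(E_\lambda)$ spanned by $e_1'+\tau'(\lambda)e_2'$ for a flat integral basis $e_1',e_2'$ and $\operatorname{Im}\tau'>0$.

The variation $B(s)\otimes H^1(E_\lambda)(1)$ is pure of weight $0$. The class $e_1\otimes e_2'-e_2\otimes e_1'$ lies in $F^0_\irr$, at $t=1$, exactly along the curve $\tau(s)=\tau'(\lambda)$. Suppose that this curve were algebraic. Then the identity would continue along all paths in the $s$-plane that avoid a finite set, and $\tau$ would have no pole outside that set. But $\tau$ has a pole at each of the infinitely many zeros of its denominator. So the condition for all $t$ in Theorem~\ref{thm:irr} cannot be replaced by the condition at $t=1$.

\subsection{Linear relations}

Let $N_s=E(1)\oplus E(s)$ on $S=\A^1$. Then $\Res(N)=\{1\}$, $\Lambda_0=\Lambda=\Z\oplus\Z s$, and $\HL(S,N)=\Q$. So the variations $\V_a$ with $a\neq0$ are needed in Theorem~\ref{thm:main}, and Corollary~\ref{cor:dense}(1) fails without irreducibility.

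\subsection{Polynomials in one variable}

Let $S$ parametrize the polynomials $f$ of degree $r+1\geq3$ with $r$ distinct, ordered critical values. Let $N_f=H^1(\A^1,f)$. Its perverse sheaf $(f_*\Q/\Q)[1]$ is simple, since the monodromy group of $f$ is the full symmetric group.

The critical values are linearly independent functions, so $T$ is a maximal torus of $\GL_r$. It contains $d$, so $P$ is connected by Proposition~\ref{prop:gen}. Being irreducible, $P$ equals $\GL_r$. By Theorem~\ref{thm:group}, $G_f=\GL_r$ whenever the nonzero differences of critical values are distinct and the sum of the critical values is nonzero. This agrees with Katz's computations \cite[Ch.~7]{Katz}.

Now let $r\geq4$ be even, and let $f$ be an odd polynomial plus a nonzero constant. Duality and the involution $x\mapsto-x$ show that $G_f$ preserves a nondegenerate bilinear form up to scalars. So $f$ lies in the Hodge locus, although $\sigma(f)\neq0$. Hence the resonance locus cannot be omitted from Theorem~\ref{thm:main} or Corollary~\ref{cor:dense}.

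\end{document}
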